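# Interior points of Julia sets of expanding rational semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Julia set of an expanding polynomial semigroup is the closure of its interior whenever the critical exponent exceeds an absolute constant, unless the semigroup is conjugate to a semigroup of monomials or the Julia set lies in a circle. No separation, transversality or genericity is assumed. We obtain this, and a version for rational maps, from a theorem on nonlinear holomorphic iterated function systems with arbitrary overlaps of the pieces.

## 1. Introduction

Let $G=\langle f_1,\dots,f_m\rangle$ be the semigroup generated under composition by non-constant rational maps of $\overline{\mathbb C}$. Its **Fatou set** $F(G)$ is the largest open set on which $G$ is normal, and its **Julia set** $J(G)$ is the complement of $F(G)$; see [HM]. Following [S], $G$ is **expanding** if $J(G)\ne\emptyset$ and the skew product $(w,x)\mapsto(\sigma w,f_{w_1}(x))$ expands the fibers uniformly on its Julia set. The **critical exponent** of $G$ is
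$$s_0(G)=\inf\Big\{t\ge0 \ \Big|\ \sum_{g\in G}\sum_{g(y)=x}\|g'(y)\|^{-t}<\infty\text{ for some }x\in\overline{\mathbb C}\Big\},$$
where derivatives are spherical.

Sumi [S] proved that $\dim_HJ(G)\le s_0(G)$ for expanding $G$, with equality under the open set condition. When the sets $f_j^{-1}(J(G))$ overlap, $s_0(G)$ can be arbitrarily large, and one expects $J(G)$ to fill out open sets. Sumi and Urbański [SU] obtained positive area for almost every member of a transversal family whose Bowen parameter exceeds $2$.

For individual systems, Hochman's method [H] has led to dimension formulas for exponentially separated analytic systems [R] and holomorphic systems [FR]. The exact overlaps conjecture for similarities of the line was recently proved [O, KK2], and absolute continuity is known for certain projections of self-conformal measures [ARW]. These results do not give interior points. Indeed, even self-similar sets can have positive measure and empty interior [CJPPS, JX]. Interior points have been found by explicit coverings [HS] and for typical or random parameters [FF, DSSS].

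In this paper we show that a large exponent by itself forces interior points in the nonlinear case. Iterated function systems (IFS), their conformal similarity dimension $s(\Phi)$ and exponential separation are recalled in Section 2.

**Theorem 1.1 (Main Theorem A).** *There is an absolute constant $s_*$ with the following property. Let $\Phi$ be an exponentially separated holomorphic IFS. Suppose that $\Phi$ is not holomorphically conjugate to an IFS of affine maps, and that its attractor $K$ is not contained in a regular real-analytic curve. If $s(\Phi)>s_*$, then $K$ contains a disc. Moreover, some fixed disc lies in the attractor of every holomorphic IFS sufficiently close to $\Phi$.*

**Theorem 1.2 (Main Theorem B).** *Let $G=\langle f_1,\dots,f_m\rangle$ be an expanding rational semigroup whose Julia set is not contained in a circle of $\overline{\mathbb C}$. Assume one of the following.*

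1. *The $f_j$ are polynomials, at least one has degree $\ge2$, and no affine map conjugates all of them to monomials $az^d$, $d\ge1$.*
2. *Each $f_j$ has degree $d_j\ge4$ and $2d_j-2$ distinct critical values, and no two generators share a critical value.*

*If $s_0(G)>s_*+2$, then $J(G)$ is the closure of its interior. Moreover, some fixed disc lies in the Julia set of every semigroup generated by sufficiently small perturbations of $f_1,\dots,f_m$.*

**Remark 1.** A Kleinian group with nonempty domain of discontinuity has critical exponent at most $2$. In the same spirit, Main Theorem B bounds the exponent of polynomial semigroups with nowhere dense Julia set by a universal constant. The two exceptions are necessary; see Section 6.

**Remark 2.** The constant $s_*$ is computable from the proof, but it is enormous. The optimal threshold in Main Theorem B may well be $2$. We do not prove this.

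The proof of Main Theorem A has two parts. In Section 3 we use a theorem of Zahl [Z] to find, in any large exponentially separated family of holomorphic functions, a large subfamily whose members are almost translates of each other on a small disc. In Section 4 we use such subfamilies as digit sets. We place them so that many digits act at every scale, and we use the nonlinearity to put them in general position. We then choose the digits, scale by scale, so as to reach any prescribed point of a disc. In Section 5 we construct a suitable IFS from inverse branches of elements of $G$.

Several ideas have precedents. Reduction to polynomials is used in [R, FR], and accumulating independent choices at a given scale is central to [KK1]. Random multipliers go back to Marstrand's projection theorem, and Steinhaus' argument is used for interior points in [FF]. The robust covering is in the spirit of [BD, MY]. The separation argument in Section 5 uses the dual IFS of [BKT, K].

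## 2. Preliminaries

**Notation.** $\mathbb D$ is the unit disc, $\|f\|_W=\sup_W|f|$, and $e(z)=\exp(2\pi i\operatorname{Re}z)$. We put $\hat\mu(\xi)=\int e(\xi z)\,d\mu(z)$. Constants $C,c$, and those implicit in $O(\cdot)$ and $\asymp$, do not depend on the small parameters $r,\theta$ or on running indices.

### 2.1. Rational semigroups

Let $G$ be expanding and contain a map $g_0$ of degree at least two. Let $P(G)$ be the closure of the set of critical values of elements of $G$. The following facts can be found in [S].

- $J(G)$ is backward invariant, $P(G)$ is forward invariant, and $P(G)\subset F(G)$.
- There is $\lambda>1$ such that $\|g'(y)\|\ge c\lambda^n$ whenever $g$ is a product of $n$ generators and $g(y)\in J(G)$.
- Non-exceptional backward orbits accumulate on the whole Julia set.

Exceptional points of $g_0$ lie in $P(G)$. Hence, for $x\in J(G)$, the backward orbit of $x$ under $G$ is dense in $J(G)$, and its backward orbit under $g_0$ accumulates on all of $J(g_0)$.

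**Theorem 2.1** ([BE, Theorem 2]). *If a nonempty relatively open subset of the Julia set of a rational map of degree $\ge2$ lies in a smooth curve, then the Julia set lies in a circle.*

### 2.2. Iterated function systems

A **holomorphic IFS** on a bounded domain $\Omega$ is a finite family $\Phi=\{\phi_a\}_{a\in\Lambda}$ of maps, univalent near $\overline\Omega$, with $\phi_a(\overline\Omega)\subset\Omega$ and $0<|\phi_a'|<1$ on $\overline\Omega$. We write $\phi_u$ for the composition along a word $u$, and we use bounded distortion freely. The **attractor** is the nonempty compact set $K=\bigcup_a\phi_a(K)$.

The **conformal similarity dimension** $s(\Phi)$ is the zero of
$$t\mapsto\lim_n\frac1n\log\sum_{u\in\Lambda^n}\|\phi_u'\|_\Omega^t .$$
The system is **exponentially separated** if there is $c>0$ such that, for infinitely many $n$, we have $\|\phi_u-\phi_{u'}\|_\Omega\ge c^n$ for all distinct $u,u'\in\Lambda^n$. A **regular real-analytic curve** is an embedded one-dimensional real-analytic submanifold of $\mathbb C$.

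The following is a special case of [FR, Corollary 1.6].

**Theorem 2.2.** *If $\Phi$ is exponentially separated and not holomorphically conjugate to an affine IFS, and $K$ is not contained in a regular real-analytic curve, then $\dim_HK=\min\{2,s(\Phi)\}$.*

### 2.3. Two selection lemmas

Let $1/\rho$ be a large integer. Divide $[-\frac12,\frac12)^D$ into *level $k$ cubes* of side $\rho^k$. A subset $Y$ is **$\rho$-uniform of depth $L$**, with branching numbers $N_0,\dots,N_{L-1}$, if:

- each level $k$ cube meeting $Y$ contains exactly $N_k$ level $k+1$ cubes meeting $Y$;
- distinct level $k$ cubes meeting $Y$ are non-adjacent, for $k\le L$;
- each level $L$ cube contains at most one point of $Y$.

**Lemma 2.3.** *A set $X$ with at most one point in each level $L$ cube has a $\rho$-uniform subset of depth $L$ with at least $(C_D\log\frac1\rho)^{-L}\#X$ elements.*

*Proof.* Fixing the parities of the integer coordinates of the cubes at all levels gives non-adjacency, at the cost of a factor $2^{DL}$. Then take $k=L-1,\dots,0$ in turn. Keep those level $k$ cubes whose number of occupied children lies in the most heavily populated dyadic range $[N_k,2N_k)$, and keep $N_k$ children of each. ∎

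**Lemma 2.4.** *Let $\mathcal G_0,\mathcal G_1,\dots$ be finite partitions of a probability space, each refining the preceding one. Let $E_j$ be a union of atoms of $\mathcal G_j$. Suppose that $\mathbb P(E_j)\le20^{-L}$ and $\mathbb P(E_{j+L}\mid\mathcal G_j)\le20^{-L}$ for all $j$. Then some atoms can be declared* alive *so that:*

1. *some atom of $\mathcal G_0$ is alive;*
2. *alive atoms of $\mathcal G_j$ are disjoint from $E_j$;*
3. *alive atoms of $\mathcal G_{j+1}$ fill at least $9/10$ of each alive atom of $\mathcal G_j$.*

*Proof.* Put $Z_j=\sum_{l=0}^{L-1}20^l\,\mathbb P(E_{j+l}\mid\mathcal G_j)$. Call an atom of $\mathcal G_j$ alive if $Z_j<1$ on it. We have $\mathbb EZ_0<1$, $Z_j\ge1_{E_j}$, and $\mathbb E(Z_{j+1}\mid\mathcal G_j)\le(Z_j+1)/20$. Markov's inequality gives statement 3. ∎

## 3. Families of holomorphic functions

The aim of this section is the following proposition. It is essential that $s(\kappa)$ does not depend on $S$.

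**Proposition 3.1.** *For each $\kappa\in\mathbb N$ there is $s(\kappa)$ with the following property. Given $S\in\mathbb N$, there are $d\in\mathbb N$ and $\epsilon>0$ such that the following holds whenever $1/r$ is a large integer.*

*Let $\mathcal U$ be a set of at least $r^{-s(\kappa)}$ holomorphic maps $r^{-1}\mathbb D\to\frac12\mathbb D$, any two at distance at least $r^S$ in $\|\cdot\|_{\mathbb D}$. Then, for every $y\in\frac34\mathbb D$ outside a set of area $r^\epsilon$, there are at least $r^{-\kappa}$ members of $\mathcal U$ whose pairwise differences $\psi$ satisfy*
$$|\psi(y)|\ge r^d,\qquad \|\psi\|_{B(y,r^4)}\le4|\psi(y)|.\tag{3.1}$$

We use the polynomial case of the main technical theorem of [Z, Section 1.4].

**Theorem 3.2 (Zahl).** *Let $d\ge1$ and $\epsilon>0$, and let $\delta$ be sufficiently small. Let $F$ be a finite set of real polynomials of degree at most $d$ with coefficients in $[-1,1]$. Suppose that each ball of radius $\rho\ge\delta$ in $C^d([-1,1])$ contains at most $\rho/\delta$ members of $F$. If $f^\delta$ denotes the $\delta$-neighborhood of the graph of $f$ over $[-1,1]$, then*
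$$\int\Big(\sum_{f\in F}1_{f^\delta}\Big)^{1+1/d}\le\delta^{1-\epsilon}\,\#F.$$

**Lemma 3.3.** *Fix $d\ge1$ and $\eta>0$, and let $N$ be large. Let $F$ be a finite set of complex polynomials of degree at most $d$. Suppose that $N$ divides $\#F$, and that $1\le\|f-g\|_{\mathbb D}\le N^d$ for distinct $f,g\in F$. Then every $y\in\mathbb D$ outside a set of area $N^{-1/(10d)}$ has the following property: each $F'\subset F$ with $\#F'\ge\eta\#F$ contains at least $N^{1/4}$ elements whose values at $y$ are $N^{-5}$-separated.*

*Proof.* Split $F$ into groups of size $N$. Let $n(f,y)$ be the number of $g$ in the group of $f$ with $|f(y)-g(y)|<N^{-5}$.

Fix a group $F_0$, a member $f_0\in F_0$, and $\sigma\in[-1,1]$. For a random unit complex number $\omega$, a given pair satisfies
$$\sup_{t\in[-1,1]}|\operatorname{Re}\omega(f-g)(t+i\sigma)|<N^{-3}$$
with probability $O(N^{-3})$. Choose $\omega$ so that no pair in $F_0$ does. Put $\delta=2N^{-d-6}$. The real polynomials
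$$t\mapsto N^{-d-1}\operatorname{Re}\omega(f-f_0)(t+i\sigma),\qquad f\in F_0,$$
are $N^2\delta/2$-separated, so Theorem 3.2 applies to them. The vertical $\delta/2$-neighborhood of the graph belonging to $f$ is covered, above $t$, at least $n(f,t+i\sigma)$ times. Hence
$$\frac1N\sum_{f\in F_0}\int_{-1}^1n(f,t+i\sigma)^{1/d}\,dt\le N^{1/(4d)}.$$

Integrate in $\sigma$, average over the groups, and apply Markov's inequality twice. For $y$ outside a set of area $N^{-1/(10d)}$, the proportion of $f\in F$ with $n(f,y)>N^{1/2}$ is less than $\eta/2$. For such $y$, some group contains at least $\eta N/2$ elements of $F'$ with $n(f,y)\le N^{1/2}$. A greedy choice gives at least $\eta N^{1/2}/2\ge N^{1/4}$ separated values. ∎

**Preparation for the proof of Proposition 3.1.** Put $N=1/r$, $h=4\kappa$ and $k_0=0$. Define
$$e_i=8(k_i+2)^2,\qquad l_i=5e_i+1,\qquad k_{i+1}=l_i+7\qquad(0\le i<h),$$
$$\tau=k_h,\qquad s(\kappa)=h(8\tau+1)+1,\qquad d=S+\tau+10.$$
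Replace each member of $\mathcal U$ by its Taylor polynomial of degree $d$. On $2\mathbb D$ the error is at most $r^d$, and the polynomials are bounded by $1$.

**Definition 3.4.** Let $W\subset2\mathbb D$ be a disc. A *tree of height $0$ on $W$* is a single one of these polynomials. A *tree of height $j+1$ on $W$* is a union of $N$ trees of height $j$, called its branches, for which there is $\sigma\ge r^{d-7}$ such that, in the norm $\|\cdot\|_W$, different branches are at distance at least $\sigma$ and each branch has diameter at most $r^6\sigma$.

**Lemma 3.5.** *Either there is a tree of height $h$ on $\mathbb D$, or there is one on $B(y,r)$ for every $y\in\mathbb D$ outside a set of area $hr^{1/(10d)}$.*

*Proof.* Apply Lemma 2.3 to the real and imaginary parts of the coefficients, with $\rho=r$ and $L=S+1$. We obtain a uniform subset with branching numbers $N_k$, where $\prod N_k\ge N^{s(\kappa)-1}$. Put $N_k=1$ for $k\ge L$. Recall that $\|f\|_{\mathbb D}$ dominates each coefficient of $f$.

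*Case 1: $N_k<N^\tau$ for all $k$.* Starting at level $0$, pass through consecutive levels until the product of their branching numbers first reaches $N$. Then skip seven levels, and repeat. Each repetition uses a product less than $N^{8\tau+1}$, so $h$ repetitions are possible.

At each repetition, choose $N$ of the cubes reached, and inside each choose one occupied cube seven levels deeper. If the cubes reached have side $\sigma$, they are at distance at least $\sigma\ge r^{S+1}$, and the deeper cubes have diameter at most $Cr^7\sigma$ in $\|\cdot\|_{\mathbb D}$. This gives a tree of height $h$ on $\mathbb D$.

*Case 2: $N_k\ge N^\tau$ for some $k$.* Choose $N^\tau$ polynomials in one level $k$ cube and in distinct level $k+1$ cubes. Subtract one of them and divide by $r^{k+1}$. The resulting set $F$ is $1$-separated and has coefficients $O(r^{-1})$.

Apply Lemma 3.3 to $F$, with $\eta=1/(2h)$ and with $N^{e_i}$ in place of $N$, for each $i<h$. Let $y$ be outside all the exceptional sets. For $f\in F$ write $f(y+rz)=\sum c_jz^j$, so that $|c_j|\le Cr^{j-1}$. Let $\mathcal Q_l$ be the partition of $F$ according to the cube of side $r^l$ containing $(c_j)$. It has at most $CN^{(l+1)(l+2)}\le N^{(l+2)^2}$ atoms.

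Put $F_h=F$. For $i=h-1,\dots,0$, obtain $F_i$ from $F_{i+1}$ by deleting each atom of $\mathcal Q_{k_i}$ in which $F_{i+1}$ meets fewer than $N^2$ atoms of $\mathcal Q_{l_i}$. The deleted set meets at most
$$N^{(k_i+2)^2+2}<N^{e_i/4}$$
atoms of $\mathcal Q_{l_i}$. Within one such atom, the values at $y$ differ by less than $r^{5e_i}$. By the choice of $y$, the deleted set therefore has fewer than $\#F/(2h)$ elements. Hence $F_0\neq\emptyset$.

We claim that each atom of $\mathcal Q_{k_i}$ meeting $F_i$ contains, after the normalization is undone, a tree of height $h-i$ on $B(y,r)$. This is trivial for $i=h$. For $i<h$, choose $N$ pairwise non-adjacent cubes among the $N^2$ available atoms of $\mathcal Q_{l_i}$. In each of them choose an atom of $\mathcal Q_{k_{i+1}}$ meeting $F_{i+1}$, and apply downward induction. We may take $\sigma=r^{k+1+l_i}\ge r^{d-7}$. The case $i=0$ proves the lemma. ∎

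**Lemma 3.6.** *Let a tree of height $j\le h$ be given on a disc $W$ of radius $1$ or $r$. For $y\in W$ outside a set of relative area $O(r^{1/(10d)})$, the tree contains at least $N^{j/4}$ polynomials whose pairwise differences satisfy*
$$|\psi(y)|\ge r^{d-1},\qquad\|\psi\|_{B(y,r^4)}\le3|\psi(y)|.$$

*Proof.* Rescale $W$ to $\mathbb D$. We prove the statement with $B(y,r^3)$ in place of $B(y,r^4)$, by induction on $j$. Choose a representative in each branch. Discard the points $y$ which

- are within $r^3$ of $\partial\mathbb D$;
- are exceptional in Lemma 3.3 for the representatives divided by $\sigma$, with $\eta=1/2$;
- are within $r^2$ of a zero of a difference of two representatives; or
- are exceptional for more than half of the branches.

The third set has area $O(N^2r^4)$, and the fourth is controlled by Markov's inequality. So the discarded area is $O(r^{1/(10d)})$.

For any remaining $y$, there are $N^{1/4}$ branches for which $y$ is not exceptional and whose representatives have $r^5\sigma$-separated values at $y$. Take the union of the subsets given by induction in these branches.

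Let $\psi_0$ be a difference of two of the chosen representatives. Factoring it gives $|\psi_0|\le(1+r)^d|\psi_0(y)|$ on $B(y,r^3)$. Any difference $\psi$ of members of the same two branches satisfies
$$\|\psi-\psi_0\|_{\mathbb D}\le2r^6\sigma\le2r|\psi_0(y)|.$$
Both required estimates follow. ∎

**Proof of Proposition 3.1.** Combine Lemmas 3.5 and 3.6. In the second alternative of Lemma 3.5, use the identity
$$\operatorname{area}(E)=\int_{\mathbb D}\frac{\operatorname{area}(E\cap B(y,r))}{\pi r^2}\,dy\qquad(E\subset\tfrac34\mathbb D).$$
The exceptional area is $O(r^{1/(10d)})$, so we may take $\epsilon=1/(20d)$. Restoring the Taylor remainders gives (3.1). ∎

## 4. Main Theorem A

Put $\kappa=10^{21}$ and $s_*=s(\kappa)+2$. Throughout this section $\Phi$ satisfies the assumptions of Main Theorem A. By Theorem 2.2, $\dim_HK=2$.

### 4.1. Digits and multipliers

Conjugate by the Koenigs map of one generator $p$; this map is univalent on $\Omega$. We may thus assume that $p(z)=\lambda_0z$ and $3\mathbb D\subset\Omega$. The conjugacy is bi-Lipschitz on $\bigcup_a\phi_a(\Omega)$, so exponential separation is preserved.

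Fix $j_0$ with $p^{j_0}\phi_a(\Omega)\subset\frac12\mathbb D$ for all $a$. Let $\mathcal S$ be the semigroup of maps $p^{j_0}\phi_u$, where $u$ is a nonempty word, and put $K_0=p^{j_0}(K)$. By bounded distortion,
$$\text{for $x\in K_0$ and small $\rho$, some $v\in\mathcal S$ has $|v'(0)|\asymp\rho$ and $|v(0)-x|\le C\rho$.}\tag{4.1}$$
Given $r$, let $\bar p=p^k$, where $k$ is least with $|\lambda_0|^k\le r$. By Koebe's theorem, for $v\in\mathcal S$ the derivative of $v\bar p$ is constant on $\mathbb D$ up to a factor $1+O(r)$.

**Lemma 4.1.** *There is $L\in\mathbb N$ such that the following holds for arbitrarily small $\theta\in2^{-\mathbb N}$, with $r=\theta^{10}$. There are a number $\lambda$ with $|\lambda|\asymp r^8$, a $\theta$-uniform set $T\subset\frac12\mathbb D$ of depth $L$ with $\#T\ge\theta^{-\kappa}$, and maps $f_t\in\mathcal S$ $(t\in T)$ such that, on $\mathbb D$,*
$$f_t'=\lambda(1+O(r)),\qquad f_t-f_{t'}=(t-t')(1+O(r)).\tag{4.2}$$

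*Proof.* Let $n$ be a large length at which exponential separation holds. Put $\ell=\lfloor n/C_1\rfloor$, where $C_1$ is a large constant.

Submultiplicativity gives $\sum_{u\in\Lambda^\ell}|\phi_u'(0)|^{s(\Phi)}\ge c$. Pigeonholing the size of the derivative, we find $r\in2^{-10\mathbb N}$ with $\log(1/r)\asymp\ell$, and at least $c\,r^{-s(\Phi)}/\ell$ maps $p^{j_0}\phi_u$ whose derivative at $0$ has modulus $\asymp r$. At the cost of a further factor $Cr^{-2}$, these derivatives agree up to a factor $1+O(r)$. At least $r^{-s(\kappa)}$ maps remain.

Compose them on the right with $\bar p$, and call the resulting family $\mathcal U$. Its members extend to maps $r^{-1}\mathbb D\to\frac12\mathbb D$. They are given by distinct words of a common length, which is less than $n-j_0$ if $C_1$ is large. Padding on the right with $p$ to length $n$ shows that they are $c^n$-separated on $\mathbb D$. So they are $r^S$-separated, with $S$ independent of $n$.

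Since $\dim_HK_0=2$, the $r^5$-neighborhood of $K_0$ has area $r^{o(1)}$. It therefore contains a point $y$ at which Proposition 3.1 gives a subfamily $\mathcal U_y$. By (4.1), choose $v\in\mathcal S$ with $|v'(0)|\asymp r^5$ and $v(\mathbb D)\subset B(y,Cr^5)$.

Consider the maps $f=Uv\bar p$ with $U\in\mathcal U_y$, and index them by $t=f(0)$. Their derivatives satisfy the first estimate in (4.2). The second follows from (3.1) and Cauchy's estimate. The points $t$ are $r^d/2$-separated. Apply Lemma 2.3 to them with $L=10d+1$. ∎

**Lemma 4.2.** *For small $\theta$ and $r=\theta^{10}$, there is a finitely valued random variable $a$, with $|a|\asymp1$, such that*
$$|\mathbb E\,e(\zeta a)|\le\theta^{1/4}\qquad(\theta^{-2/5}\le|\zeta|\le\theta^{-10}),\tag{4.3}$$
*and such that for each value of $a$ some $w_a\in\mathcal S$ satisfies $w_a'=r^{32}a(1+O(r))$ on $\mathbb D$.*

*Proof.* Some $q\in\mathcal S$ is not affine. Let $v$ range over the members of $\mathcal S$ with $|v'(0)|\asymp r$, with the constants of (4.1). Let $A$ consist of the numbers $r^{-2}(pv\bar p)'(0)$ and $r^{-2}(qv\bar p)'(0)$. This set lies in a fixed annulus, and $A/A$ contains all the numbers $q'(v(0))/\lambda_0$.

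Write $\operatorname{cov}$ for the covering number at scale $r$. The function $q'$ is bi-Lipschitz near some point of $K_0$, and every neighborhood of that point contains a conformal copy of $K$. Hence $\operatorname{cov}(A/A)\ge r^{-2+o(1)}$. Ruzsa's triangle inequality in $\mathbb C^*$ gives
$$\operatorname{cov}(A^j)\operatorname{cov}(A/A)\le C_j\operatorname{cov}(A^{j+1})^2.$$
Indeed, fix a representation $x=a_1/a_2$ for each $x$ in a separated subset of $A/A$. The pair $(a_1b,a_2b)$ then determines $x$, and hence $b$, to precision $O(r)$.

Starting from $A^0=\{1\}$, we get $\operatorname{cov}(A^j)\ge r^{-2+2^{1-j}+o(1)}$. So $A^8$ has an $r$-separated subset with at least $r^{-2+1/100}$ points. Its uniform measure $\mu$ satisfies
$$\mu(B(z,\rho))\le C\theta^{-1/10}\rho^2\qquad(\rho\ge r).$$
Let $a$ be the product of two independent samples of $\mu$. The map $w_a$ is the composition of the sixteen corresponding maps.

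It remains to prove (4.3), which is the usual double large sieve estimate. Put $H(z)=\hat\mu(\zeta z)\chi(z)$, where $\chi$ is a fixed Schwartz function with compactly supported Fourier transform and $|\chi|\ge1$ on the support of $\mu$. The spectrum of $H$ lies in a disc of radius $C|\zeta|$. The ball estimate at scale $1/|\zeta|$ and Plancherel's theorem give
$$|\mathbb E\,e(\zeta a)|^2\le\int|H|^2d\mu\le C\theta^{-1/10}\|H\|_2^2\le C\theta^{-1/5}|\zeta|^{-2}.$$
This implies (4.3). ∎

### 4.2. The linear model

Write the branching numbers of $T$ as $N_k=\theta^{-\beta(k)}$, and put $\beta(k)=0$ outside $[0,L)$. Then $0\le\beta\le2$ and $\sum\beta(k)\ge\kappa$. The next lemma is a dilation argument of the type used in [AP].

**Lemma 4.3.** *There is a $2000$-separated set $Z\subset\mathbb Z$ such that $\sum_{j\in Z}\beta(n-j)\ge136$ for every $n\in\mathbb Z$.*

*Proof.* Put $\gamma=10^{-5}$ and $B=\sum\beta(k)$. Let $\chi(x)=\max\{0,1-\operatorname{dist}(x,\mathbb Z)/\gamma\}$. Its Fourier coefficients $\chi_l$ are nonnegative, they sum to $1$, and $\chi_0=\gamma$. Hence
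$$\sum_k\beta(k)\chi((n-k)\alpha)\ge\gamma B-R(\alpha),\qquad R(\alpha)=\sum_{l\ne0}\chi_l\Big|\sum_k\beta(k)e(kl\alpha)\Big|.$$
By Parseval's identity, $\int_0^1R\le\sqrt{2B}$. Choose $\alpha\in[3\gamma,4\gamma]$ with $R(\alpha)\le\sqrt{2B}/\gamma$. Since $B\ge10^{21}$, the right side of the inequality is at least $136$.

Take $Z=\{j\mid\operatorname{dist}(j\alpha,\mathbb Z)\le\gamma\}$. It is $2000$-separated, because $\operatorname{dist}(j\alpha,\mathbb Z)>2\gamma$ for $0<j<2000$. ∎

Put $n_0=0$. Let $n_1<n_2<\cdots$ be the elements $\ge500$ of $\bigcup_{g=0}^3(Z+500g)$. We say that $i$ has **class** $g$ if $n_i\in Z+500g$. The gaps $n_i-n_{i-1}$ are bounded and are at least $500$.

Given values $a_1,a_2,\dots$ of $a$, define $b_0=1$ and
$$b_i=b_{i-1}\lambda\lambda_0^{k_i}r^{32}a_i,$$
where the integer $k_i$ is determined by
$$|\lambda_0|\theta^{n_i}<|b_{i-1}\lambda\lambda_0^{k_i}r^{32}|\le\theta^{n_i}.$$
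Then $|b_i|\asymp\theta^{n_i}$. Since $|\lambda|r^{32}\asymp\theta^{400}$, we have $k_i\ge0$. The maps $w_i=p^{k_i}w_{a_i}\in\mathcal S$ range over a finite set and satisfy
$$w_i'=\frac{b_i}{\lambda b_{i-1}}(1+O(r))\quad\text{on }\mathbb D.\tag{4.4}$$

**Definition 4.4.** Let $X_g$ be the space of sequences $(t_i)$ in $T$, indexed by the $i$ of class $g$, with the uniform product measure. Define $\pi_g=\sum b_it_i$ on $X_g$. An **$n$-cell** is a nonempty subset of $X_g$ obtained by prescribing the level $n-n_i$ square containing $t_i$, for each $i$ with $n_i\le n$. An index $i$ is **active** at time $n$ if $n-L<n_i\le n$.

On an $n$-cell $c$, the coordinates are independent, and $t_i$ is constant when $n_i\le n-L$. Moreover, for two points of $c$,
$$|b_i(t_i-t_i')|\le C\theta^{\max(n,n_i)}.\tag{4.5}$$
In particular, $\operatorname{diam}\pi_g(c)\le C\theta^n$. Put $n_*=L+500$ and
$$I(c)=\theta^{2n}\int_{\theta^{-3/2}\le\theta^n|\xi|\le\theta^{-7}}\ \prod_i\big|\mathbb E\big(e(\xi b_it_i)\mid c\big)\big|^2\,d\xi,$$
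where the product is over the active indices of class $g$.

**Lemma 4.5.** *The $a_i$ can be chosen so that, for every class and every $n\ge n_*$, the mean of $I(c)$ over the $n$-cells is at most $\theta^2$.*

*Proof.* Choose the $a_i$ independently at random. Averaging over the cells replaces the factor with index $i$ by the nonnegative number
$$\varphi_i(\xi)=\mathbb E\,e(\xi b_i(t-t')).$$
Here $t,t'$ are independent points of $T$ in a common random square of level $k=n-n_i$. With probability $1-N_k^{-1}$ we have $\theta^{k+1}\le|t-t'|\le2\theta^k$.

Conditionally on $a_1,\dots,a_{i-1}$, we have $b_i=ba_i$, where $b$ is fixed and $|b|\asymp\theta^{n_i}$. For the pairs just described and the relevant $\xi$,
$$c\theta^{-1/2}\le|\xi b(t-t')|\le C\theta^{-7}.$$
By (4.3), the conditional expectation of $\varphi_i(\xi)$ is at most $N_k^{-1}+\theta^{1/4}\le2\theta^{\beta(k)/8}$.

Apply this bound successively, starting with the largest active index. By Lemma 4.3, $\mathbb E\prod_i\varphi_i(\xi)\le2^L\theta^{17}$. So the expected mean of $I(c)$ is at most $C\theta^3$. The same bound holds conditionally on all $a_i$ with $n_i\le n-L$.

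Thus the required estimate fails at time $n$ with conditional probability at most $C\theta$, and its failure is determined by the $a_i$ with $n_i\le n$. For small $\theta$, Lemma 2.4 gives an infinite nested sequence of alive atoms. This is the required choice. ∎

Fix these $a_i$. We use classes $0,1$ at the times $n_*+6j$, and classes $2,3$ at the times $n_*+3+6j$, where $j\ge0$. The **children** of an $n$-cell are the $(n+6)$-cells contained in it.

**Lemma 4.6.** *For each class there is a family of* alive *cells, including one at the first time of that class, with the following property. Each alive $n$-cell $c$ has a base point $\omega_c\in c$ such that the $\theta^{n+6}$-neighborhood of the image under $\pi_g$ of its alive children covers at least $4/5$ of $B(\pi_g(\omega_c),\theta^{n+2})$.*

*Proof.* The event $I(c)>\theta$ has probability at most $\theta$ and depends only on the active coordinates. It is therefore independent of the partition into $(n-6L)$-cells. By Lemma 2.4, we can choose alive cells with $I(c)\le\theta$, each filled to proportion $9/10$ by alive children.

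Fix an alive $n$-cell $c$, and let $\nu$ be the law of $\theta^{-n}\pi_g$ on $c$. Its support has diameter at most $C$, and
$$\int_{\theta^{-3/2}\le|\xi|\le\theta^{-7}}|\hat\nu|^2\le\theta.$$
Let $H$ be the convolution of $\nu$ with a standard mollifier supported in $B(0,\theta^6)$. Let $Y$ be the $\theta^6$-neighborhood of the rescaled image of the alive children. Then $\int_YH\ge9/10$ and $\operatorname{area}(Y)\le C$.

Write $H=H_0+H_1$, where $H_0$ is obtained from $H$ by a smooth Fourier cutoff at scale $\theta^{-3/2}$, equal to $1$ on $|\xi|\le\theta^{-3/2}$. Then $\|\nabla H_0\|_1\le C\theta^{-3/2}$. The displayed estimate and the rapid Fourier decay of the mollifier give $\|H_1\|_2^2\le C\theta$. Consequently,
$$\int H(z)1_Y(z+u)\,dz\ge\frac9{10}-C\theta^{1/2}\qquad(|u|\le\theta^2).$$
Averaging in $u$, we find $z\in\operatorname{supp}H$ such that $Y$ covers at least $89/100$ of $B(z,\theta^2)$. Move $z$ by at most $\theta^6$ to a point of $\operatorname{supp}\nu$, and take a preimage of that point as $\omega_c$. ∎

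**Lemma 4.7.** *Let $c_1,c_2$ be alive $n$-cells of the two classes $g_1,g_2$ used at time $n$. If $|u|\le\theta^{n+2}/10$, then they have alive children $c_1',c_2'$ such that*
$$\Big|\sum_{j=1}^2\big(\pi_{g_j}(\omega_{c_j'})-\pi_{g_j}(\omega_{c_j})\big)-u\Big|\le C\theta^{n+6}.$$

*Proof.* Translate the two covered sets in Lemma 4.6 to subsets $Y_1,Y_2$ of $B=B(0,\theta^{n+2})$. The sets $Y_1$ and $u-Y_2$ have total area at least $1.6\operatorname{area}(B)$. They lie in a disc of area $1.21\operatorname{area}(B)$, so they intersect. Finally, the image of each child has diameter at most $C\theta^{n+6}$. ∎

### 4.3. Passing to the attractor

**Proof of Main Theorem A.** For $\omega=(t_i)\in T^{\mathbb N}=X_0\times\dots\times X_3$, define
$$\Pi(\omega)=\lim_{j\to\infty}w_1f_{t_1}\cdots w_jf_{t_j}(0)\in K,\qquad\pi(\omega)=\sum_ib_it_i.$$
Put $H_i=w_1f_{t_1}\cdots w_{i-1}f_{t_{i-1}}w_i$ and $D_i(\omega)=H_i'(0)/b_i$.

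The set $w_i(\mathbb D)\subset\frac12\mathbb D$ has diameter $O(r)$. Koebe's theorem and (4.4) therefore give $H_i'=H_i'(0)(1+O(r))$ on $\mathbb D$, uniformly in $i$. Using (4.2), we obtain
$$D_{i+1}(\omega)=D_i(\omega)(1+O(r)).\tag{4.6}$$
Changing the coordinates one at a time and using (4.2) again, we get
$$\Pi(\omega')-\Pi(\omega)=\sum_iD_i(\omega')\,b_i(t_i'-t_i)(1+O(r)).\tag{4.7}$$

Let $i(n)$ be the least $i$ with $n_i>n-L$. Suppose that $\omega$ and $\omega'$ lie in the same $n$-cell in each class. They agree before $i(n)$, so $D=D_{i(n)}$ has the same value at both. There are at most $L$ active indices, and the later terms decrease geometrically. Hence (4.5)–(4.7) give
$$\big|\Pi(\omega')-\Pi(\omega)-D\,(\pi(\omega')-\pi(\omega))\big|\le C|D|\,r\theta^n.\tag{4.8}$$

A **state** at time $n=n_*+3j$ consists of alive $n$-cells for the two classes used at time $n$, and alive $(n+3)$-cells for the other two. Their base points together form a sequence $\omega$. We say that the state *approximates* $x\in\mathbb C$ if
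$$|x-\Pi(\omega)|\le|D_{i(n)}(\omega)|\,\theta^{n+5/2}.$$

*Claim.* If a state at time $n$ approximates $x$, then so does a state at time $n+3$.

To prove this, apply Lemma 4.7 with $u=(x-\Pi(\omega))/D$. Replace the two $n$-cells by the resulting children, and keep the other two cells. This is a state at time $n+3$; call its sequence $\omega'$. By (4.8), and since $r=\theta^{10}$,
$$|x-\Pi(\omega')|\le C|D|\theta^{n+6}.$$
We have $i(n+3)\le i(n)+1$, so $D_{i(n+3)}(\omega')=D(1+O(r))$. For small $\theta$, the error is therefore at most $|D_{i(n+3)}(\omega')|\theta^{n+3+5/2}$. The claim follows.

There is a state at time $n_*$, and it approximates every point $x$ of a disc. By the claim, each such $x$ is approximated at all later times. By (4.6), the errors tend to zero. Since $K$ is closed, $x\in K$.

Finally, this subsection used only (4.2), (4.4), and the fact that the finitely many maps $f_t,w_i$ send $2\mathbb D$ univalently into a compact subset of $\frac12\mathbb D$. These properties persist under small perturbations of $\Phi$, with the same $T,\lambda,b_i$ and slightly larger constants. The center and radius of the disc vary continuously. Hence a fixed smaller disc lies in all nearby attractors. ∎

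## 5. Main Theorem B

Let $G$ satisfy the assumptions of Main Theorem B. We may assume that $\infty\in P(G)$, conjugating by a Möbius map in case 2. Spherical and Euclidean derivatives are then comparable on $J(G)$.

**Definition 5.1.** Let $M\in G$. Two elements $P,Q\in G$ of the same degree are **linked** if
$$P\circ M\circ F=Q\circ M\circ H$$
for some non-constant functions $F,H$ on $\mathbb C$. In case 1 these are required to be entire, and in case 2 meromorphic.

The proof of the next lemma uses familiar arguments on curves with separated variables; compare [P1, P2].

**Lemma 5.2.** *There is $M\in G$, of degree at least two and with a repelling fixed point, such that each element of $G$ is linked to a bounded number of elements.*

*Proof.* *Case 1.* First we find $g_0\in G$ of degree at least two which is not conjugate to a monomial. If a generator $f$ of degree at least two is conjugate to a monomial, normalize it as $z^d$. Some generator $g$ then has a nonzero root, and $f\circ g\circ f$ has at least two finite critical points. So $g_0$ exists.

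The number of distinct critical points of $g_0^k$ tends to infinity, since otherwise $g_0$ would have a finite exceptional point. Suppose that all iterates have at most two finite critical values. Then $g_0$ is postcritically finite, and its critical orbits end on cycles in $F(G)$. These cycles are superattracting, so high iterates have a multiple finite critical point.

We can therefore choose an iterate $M$ of $g_0$ such that:

- $M$ has a repelling fixed point and at least seven distinct finite critical points;
- $M$ has at least three finite critical values, or a multiple finite critical point.

Let $P,Q$ be linked. The pair $(F,H)$ maps into an irreducible component $\Gamma'$ of $PM(x)=QM(y)$. The map $(M,M)$ sends $\Gamma'$ onto a component $\Gamma$ of $P(x)=Q(y)$.

Since $\deg P=\deg Q$, each of these two equations has only simple points at infinity, none in the direction of an axis. So the degree of a component equals its number of places at infinity. By Picard's theorem, this number is at most two. Hence $\Gamma$ and $\Gamma'$ are lines or conics. They are parametrized by $\mathbb C$ or $\mathbb C^*$, and both coordinates have simple poles at each puncture. Write $(x(t),y(t))$ for the parametrization of $\Gamma'$. The function $x(t)$ maps onto $\mathbb C$.

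Suppose that $\Gamma$ is a conic. Then so is $\Gamma'$, and the induced map $\mathbb C^*\to\mathbb C^*$ is $t\mapsto ct^{\pm k}$. Thus $M(x(t))=\alpha t^k+\beta t^{-k}+c'$ with $\alpha\beta\ne0$. On $\mathbb C^*$ this function has only simple critical points and at most two critical values. This contradicts the choice of $M$.

So $\Gamma$ is the graph of an affine map $A$. We have $Q=P\circ A^{-1}$ and $M(y(t))=A(M(x(t)))$. If $x(t)$ is critical for $M$, then either $y(t)$ is critical for $M$ or $y'(t)=0$. The latter holds for at most two values of $t$. Hence $\Gamma'$ contains at least five points of the finite set $\operatorname{Crit}(M)\times\operatorname{Crit}(M)$.

By Bézout's theorem, only finitely many irreducible curves of degree at most two have this property. Each determines $A$, so there are boundedly many $Q$ for a given $P$.

*Case 2.* For $i\neq j$, the curve $f_i(x)=f_j(y)$ is smooth of bidegree $(d_i,d_j)$. Its genus is $(d_i-1)(d_j-1)\ge2$.

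The monodromy group of $f_i$ is transitive and generated by transpositions, so it is the full symmetric group. Hence the non-diagonal part of $f_i(x)=f_i(y)$ is irreducible. Each transposition acts on ordered pairs of distinct sheets as a product of $2d_i-3$ transpositions. By the Riemann–Hurwitz formula, the genus is $(d_i-2)^2\ge2$.

By Picard's theorem, $f_i\circ F=f_j\circ H$ therefore forces $i=j$ and $F=H$. Removing the outer generators one at a time shows that linked elements are equal. So we may take for $M$ any element with a repelling fixed point. ∎

Let $x_0$ be a repelling fixed point of $M$. Choose a small disc $V$ centered at $x_0$ such that the concentric disc $3V$ misses $P(G)$. All inverse branches of elements of $G$ are then holomorphic and univalent on $3V$. Let $\gamma_0$ be the branch of $M^{-1}$ fixing $x_0$. We may assume that $\gamma_0(\overline V)\subset V$.

**Lemma 5.3.** *There are discs $B_1,B_2,B_3\Subset V$ such that no univalent function on $V$ maps a triple in $B_1\times B_2\times B_3$ into a line. For each $j$, some $R_j\in G$ has an inverse branch $\gamma_j:V\to B_j$.*

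*Proof.* Let $k$ be the Koenigs map of $\gamma_0$ on $V$. Suppose that $k(J(G)\cap V)$ lies in a line. By Theorem 2.1, $J(M)$ lies in a circle $\Gamma$, which is forward invariant under $M$. Since $x_0$ is not isolated in $J(M)$, this circle coincides near $x_0$ with the preimage of the line under $k$. Every point of $J(G)$ has iterated preimages under $M$ arbitrarily close to $x_0$. Hence $J(G)\subset\Gamma$, a contradiction.

So there are $z_1,z_2,z_3\in J(G)\cap V$ with non-collinear images under $k$. The triangles with vertices $\gamma_0^n(z_j)$ shrink to $x_0$, and their angles stay bounded away from zero. By Koebe's theorem, small discs about these vertices have the first property when $n$ is large.

The backward orbit of $x_0$ meets each $B_j$. Composing the corresponding branch on the right with a high power of $\gamma_0$ gives $\gamma_j$. ∎

**Lemma 5.4.** *There is a holomorphic IFS on $V$ with $s(\Phi)>s_*$ whose maps have the form*
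$$\phi_a=\gamma_{j(a)}\circ\gamma_0\circ u_a.$$
*Here all three values of $j(a)$ occur, $u_a$ is an inverse branch of $P_a\in G$, and the $P_a$ have a common degree and are pairwise unlinked.*

*Proof.* Fix $t$ with $s_*+2<t<s_0(G)$. The Poincaré series at $x_0$ diverges for exponents slightly larger than $t$. So for arbitrarily small $r$ there are at least $r^{-t}$ pairs $(g,y)$ with $g(y)=x_0$ and $|g'(y)|\asymp1/r$.

By expansion, these $g$ have word length $O(\log\frac1r)$. Hence they have only $r^{-o(1)}$ different degrees. For a fixed $g$, the inverse branches have disjoint images, so Koebe's theorem allows only $O(r^{-2})$ points $y$. We can thus keep $r^{-t+2+o(1)}$ distinct elements $g$ of one degree, with one branch for each.

Cover $J(G)$ by finitely many small discs, each having a neighborhood which is mapped into $V$ by an inverse branch of an element of $G$. After pigeonholing, one such branch, belonging to $h\in G$, returns all our images to $V$. We obtain distinct elements $P=g\circ h$ of a common degree, with branches $u:2V\to V$ satisfying $|u'|\asymp r$.

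By Lemma 5.2, a fixed proportion of these elements are pairwise unlinked. Assign the $j(a)$ so that all three values occur. Since $|\phi_a'|\asymp r$, we have $s(\Phi)\ge t-2-o(1)>s_*$ for small $r$. ∎

**Lemma 5.5.** *This IFS satisfies the assumptions of Main Theorem A.*

*Proof.* The map $\phi_a$ is an inverse branch of $g_a=P_a\circ M\circ R_{j(a)}$. For $\omega=(a_1,a_2,\dots)$, put $\phi_{\omega,n}=\phi_{a_n}\circ\dots\circ\phi_{a_1}$. Write $\mathcal N\phi=\phi''/\phi'$. Then
$$\mathcal N\phi_{\omega,n}=\sum_{j=1}^n\big((\mathcal N\phi_{a_j})\circ\phi_{\omega,j-1}\big)\,\phi_{\omega,j-1}'.$$
This converges near $\overline V$, uniformly in $\omega$, to a function $\mathcal N_\omega$ which depends continuously on $\omega$. The maps $\phi_{\omega,n}$, normalized to have value $0$ and derivative $1$ at $x_0$, converge to a univalent map $k_\omega$ with $\mathcal Nk_\omega=\mathcal N_\omega$.

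*Claim.* If $a_1\ne a_1'$, then $\mathcal N_\omega\ne\mathcal N_{\omega'}$.

We have $k_{\sigma^n\omega}\circ\phi_{\omega,n}=A_n\circ k_\omega$, where $A_n$ is affine and $A_n'\to0$. So, near $0$,
$$k_\omega^{-1}=g_{a_1}\circ\dots\circ g_{a_n}\circ k_{\sigma^n\omega}^{-1}\circ A_n.$$
By Koebe's theorem, the right side is defined on discs about $0$ whose radii tend to infinity. Thus $k_\omega^{-1}$ extends to a meromorphic function $\Psi_\omega$ on $\mathbb C$, entire in case 1, and $\Psi_\omega=g_{a_1}\circ\Psi_{\sigma\omega}\circ A_1$. If $\mathcal N_\omega=\mathcal N_{\omega'}$, then $\Psi_\omega=\Psi_{\omega'}$, so $P_{a_1}$ and $P_{a_1'}$ are linked. This proves the claim.

*Nonlinearity.* If $\psi$ conjugated all the $\phi_a$ to affine maps, the chain rule would give $\mathcal N_\omega=\mathcal N\psi$ for every $\omega$. This contradicts the claim.

*Exponential separation.* By the claim and compactness, there are $d,n_1\in\mathbb N$ and $c>0$ such that
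$$\max_{j\le d}\big|(\mathcal N\phi_w-\mathcal N\phi_{w'})^{(j)}(z)\big|\ge c\qquad(z\in\overline V)\tag{5.1}$$
whenever $w,w'$ have length at least $n_1$ and different innermost letters.

Let two distinct words of length $n$ give maps at distance $\varepsilon$ on $V$. Adding the same $n_1$ outer letters to both does not increase this distance. The resulting maps are $\phi_w\phi_v$ and $\phi_{w'}\phi_v$, with $w,w'$ as in (5.1) and $v$ possibly empty.

The set $\phi_v(V)$ contains a disc of radius at least $C^{-n}$. At its center, Cauchy's estimates show that the derivatives of $\phi_w-\phi_{w'}$ up to order $d+2$ are at most $\varepsilon C^n$. The derivatives of $\phi_w$ and $\phi_{w'}$ up to that order are bounded, and their first derivatives have modulus at least $C^{-n}$. So the left side of (5.1) is at most $\varepsilon C^n$, for a larger $C$. Hence $\varepsilon\ge cC^{-n}$.

*The attractor is not in a curve.* Suppose that $K$ lies in a regular real-analytic curve. Let $k$ be the Koenigs map of some $\phi_a$, and let $\mu$ be its multiplier. For $z\in K$ with $k(z)\ne0$, the points $\mu^nk(z)$ tend to $0$ within $k(K)$. Their directions must therefore approach the tangent line at $0$ of the image of the curve. This forces $\mu$ to be real and $k(K)$ to lie in that line. But $K$ meets each $B_j$, which contradicts Lemma 5.3. ∎

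**Proof of Main Theorem B.** Fixed points of compositions of the $\phi_a$ are repelling fixed points of elements of $G$, and they are dense in $K$. Hence $K\subset J(G)$. By Lemma 5.5 and Main Theorem A, $J(G)$ contains a disc.

The preimages of an interior point under elements of $G$ are interior points, and they are dense in $J(G)$. So $J(G)$ is the closure of its interior.

A small perturbation of the generators gives a small perturbation of the finitely many branches $\phi_a$. The perturbed attractor again lies in the Julia set. The last statement therefore follows from that of Main Theorem A. ∎

## 6. Examples

All the semigroups below have generators of degree at least two and satisfy $P(G)\subset F(G)$. They are therefore expanding [S].

**Example 6.1.** Let $c_1,\dots,c_m$ be any distinct points with $|c_j|<1/4$, and let $G=\langle z^2+c_1,\dots,z^2+c_m\rangle$. The critical orbits of $0$ stay in a compact subset of the forward invariant disc $|z|<1/2$.

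The semigroup is free. Indeed, if $A^2+c_i=B^2+c_j$ for monic non-constant polynomials $A,B$, then $A=B$ and $i=j$. All backward orbits of a finite point eventually lie in $|z|\le3/2$, where the generators have derivative at most $3$. Hence $s_0(G)\ge\log(2m)/\log3$.

By Main Theorem B, $J(G)$ is the closure of its interior whenever $m\ge3^{s_*+2}$. This holds however the parameters are clustered and whatever arithmetic relations they satisfy.

**Example 6.2.** Let $1,\alpha_1,\dots,\alpha_m$ be rationally independent. Let $G$ be generated by the maps $e(\alpha_j)z^3$ and $4e(\alpha_j)z^3$. This semigroup is free, and $s_0(G)=1+\log(2m)/\log3$. Its Julia set is a Cantor set of circles. So monomial semigroups must be excluded.

**Example 6.3.** Let $G=\langle z^2-c_1,\dots,z^2-c_m\rangle$, with distinct $c_j\in[3,4]$. As in Example 6.1, $s_0(G)\ge\log(2m)/\log6$. However, $[-3,3]$ is backward invariant, so $J(G)\subset\mathbb R$. Thus Julia sets contained in a circle must also be excluded.
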